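\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Tt}{{\mathcal T}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ks}{\operatorname{ks}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcounter{step}[section]
\renewcommand{\thestep}{\thesection.\alph{step}}
\newcommand{\step}{\par\smallskip\noindent\refstepcounter{step}\textbf{\thestep.}\ }

\begin{document}

\title[Lipschitz manifolds as branched coverings]{Lipschitz manifolds as\\ branched coverings of spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

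\begin{abstract}
We prove that every closed oriented Lipschitz manifold of dimension $n\neq4$ is a branched covering of the $n$-sphere by a map of bounded length distortion. The manifold need not have a PL structure, or even a triangulation. As a consequence, every closed oriented quasiconformal manifold of dimension $n\neq4$ carries a non-constant quasimeromorphic map. The main step is the construction of branched coverings on the product of an arbitrary compact oriented topological $4$-manifold with a circle.
\end{abstract}

\maketitle

\section{Introduction}

A basic fact of function theory is that every compact Riemann surface carries a non-constant meromorphic function, so it is a branched covering of the sphere. Alexander \cite{a} found a counterpart in all dimensions: every closed oriented piecewise linear (PL) $n$-manifold is a PL branched covering of $S^n$. Many manifolds have no PL structure \cite{ks}, and some have no triangulation at all \cite{ma}. It is still possible to do analysis on them, because Sullivan \cite{s1} proved that a topological manifold of dimension $n\neq4$ has an essentially unique Lipschitz structure and an essentially unique quasiconformal structure. The question we address is whether these structures always carry the maps that play the role of meromorphic functions.

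A \emph{Lipschitz} (resp.\ \emph{quasiconformal}) \emph{manifold} is a manifold with an atlas whose transition maps are locally bi-Lipschitz (resp.\ locally quasiconformal). A \emph{branched covering} is a continuous open map with discrete fibers. A sense-preserving branched covering $f$ between closed oriented Lipschitz $n$-manifolds has \emph{bounded length distortion} (is BLD) if there exists $L\geq1$ such that
$$
L^{-1}\operatorname{length}(\gamma)\leq\operatorname{length}(f\circ\gamma)\leq L\operatorname{length}(\gamma)
$$
for each path $\gamma$. A continuous map between oriented quasiconformal $n$-manifolds is \emph{quasiregular} if locally, in charts, it belongs to $W^{1,n}$ and satisfies an inequality $\|Df\|^n\leq K\det Df$ almost everywhere. It is called \emph{quasimeromorphic} if its target is $S^n$. BLD maps are quasiregular. We refer to \cite{mv,r} for the theory and to \cite{h} for a survey.

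Existence theorems for quasimeromorphic maps are due to Martio--Srebro \cite{ms} and Tukia \cite{t} for quotients of hyperbolic space, and to Peltonen \cite{pe} and Saucan \cite{sa} for Riemannian manifolds. All of them apply Alexander's construction to a triangulation with well-shaped simplices. Heinonen--Rickman \cite{hr} and Pankka--Wu \cite{pw} obtained BLD maps on certain non-Euclidean metric spaces built from decompositions of spheres, such as those of Semmes \cite{se}. Piergallini--Zuddas \cite{pz} proved that closed oriented topological $4$-manifolds are branched coverings of $S^4$, with no metric control.

Triangulations cannot produce a BLD map on a Lipschitz manifold whose Kirby--Siebenmann class is non-zero, even if the manifold is triangulable. Indeed, by Siebenmann--Sullivan \cite{ss} the links of a polyhedron that is a Lipschitz manifold are homotopy spheres. By the Poincar\'e conjecture such a polyhedron is a PL manifold outside a set of codimension $5$, so its Kirby--Siebenmann class vanishes. To our knowledge no BLD map onto a sphere was known on any closed Lipschitz manifold without PL structure. Our main result shows that there is no obstruction.

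\begin{thm}[Alexander's theorem for Lipschitz manifolds]\label{main}
Let $M$ be a closed connected oriented topological manifold of dimension $n\geq2$, $n\neq4$.
\begin{itemize}
\item[(i)] For each Lipschitz structure on $M$ there exists a BLD map $f:M\to S^n$.
\item[(ii)] For each quasiconformal structure on $M$ there exists a non-constant quasimeromorphic map $M\to S^n$.
\end{itemize}
\end{thm}

Sullivan \cite{s2} introduced \emph{cotangent structures} on Lipschitz manifolds as a means to detect smoothability. They are Lipschitz vector bundles whose oriented local frames are identified with $n$-tuples of flat $1$-forms, the exterior product of which is locally bounded below. Heinonen--Keith \cite{hk} proved that a cotangent structure with frames in $H^{1,2}$ forces smoothability. If $f$ is as in (i), then $f^*T^*S^n$ is a cotangent structure. Thus, without the Sobolev condition such structures exist on all closed oriented Lipschitz manifolds of dimension $n\neq4$. A second consequence is an analogue of Noether's normalization: \emph{the ring of Lipschitz functions on $M$ is an integral extension of that of $S^n$} (Appendix \ref{app}).

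To prove Theorem \ref{main} we cut $M$ into tiles, all of which are balls except for those of dimension $4$ (Section \ref{s3}). A $4$-dimensional tile $C$ may have no Lipschitz structure \cite{ds}. It acquires one, and also a suitable map, after multiplication by a circle. In the following statement $S^1=\R/\Z$, and a \emph{positive} map is a Lipschitz map that near almost every point is an orientation-preserving bi-Lipschitz embedding, with a uniform constant.

\begin{thm}\label{circle}
Let $C$ be a compact connected oriented topological $4$-manifold with a given triangulation of its boundary. Then there exist a collar $U=\partial C\times[0,1]$, a Lipschitz structure on $C\times S^1$ and a positive map $C\times S^1\to S^4\times S^1$ such that:
\begin{itemize}
\item[(i)] On $U\times S^1$ the Lipschitz structure is that of the product PL structure.
\item[(ii)] The map has a lift $\Phi:C\times\R\to S^4\times\R$ that commutes with integer translations.
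\item[(iii)] On $U\times\R$ we have $\Phi=h\times\id$, where $h:U\to S^4$ is a map whose restriction to $\partial C$ is PL and non-degenerate.
\end{itemize}
\end{thm}

We prove this in Section \ref{s4}. In Section \ref{s5} we turn the translations into dilations. This makes the suspension of $C$ self-similar at its two tips. We then assemble these suspensions into a metric space homeomorphic to $M$ and show that it is a Lipschitz manifold.

\smallskip
\noindent{\bf The four-dimensional case.}
The proof needs one direction transverse to each $4$-dimensional tile, and it uses the uniqueness of Lipschitz structures, which fails in dimension $4$ \cite{ds}. We do not know whether Theorem \ref{main} holds for $n=4$.

\section{Branched coverings}\label{s2}

In this section we fix conventions, list the results that we quote and prove two lemmas about PL maps. Our reference for PL topology is \cite{rs}. A PL map is \emph{non-degenerate} if its fibers are finite. We write $I:=[0,1]$.

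\subsection{Metric spaces and positive maps}
Metrics matter only up to bi-Lipschitz equivalence. Compact polyhedra and compact Lipschitz manifolds have a well-defined class of metrics \cite{lv}. We identify $S^p$ with the boundary of the cross-polytope in $\R^{p+1}$ and set $S^{-1}:=\varnothing$. The \emph{cone} $cY$ over a compact metric space $Y$ of diameter at most $2$ consists of the points $sy$, where $s\geq0$ and $y\in Y$, with the distance
$$
d(sy,s'y'):=|s-s'|+\min\{s,s'\}\,d(y,y').
$$
We put $|sy|:=s$ and $c\varnothing:=\{0\}$. The \emph{join} $Y*Y'$ is the subspace $\{|u|+|u'|=1\}$ of $cY\times cY'$, so $c(Y*Y')=cY\times cY'$. If finitely many spaces are attached to a given one by bi-Lipschitz embeddings of closed subsets, we endow the union with the quotient metric. A map defined on the union is then (locally) Lipschitz if and only if it is so on each piece.

\begin{remark}\label{dil}
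Let $T,T'$ be proper pointed metric spaces, each with a \emph{dilation}, that is, a bijection that fixes the base point and multiplies distances by $2$. \emph{A continuous map $T\to T'$ that commutes with the dilations and is locally Lipschitz outside the base point is Lipschitz.} Indeed, after dilating it is enough to consider pairs of points whose larger distance to the base point belongs to $[1,2]$, and these pairs form a compact set.
\end{remark}

\begin{defn}
Let $X,N$ be compact metric spaces that are oriented Lipschitz $n$-manifolds outside closed sets of Hausdorff $n$-measure zero. A Lipschitz map $f:X\to N$ is \emph{positive} if there exists $L\geq1$ such that almost every point of $X$ has a neighborhood on which $f$ is an orientation-preserving $L$-bi-Lipschitz embedding.
\end{defn}

A simplicial map is positive if and only if it embeds each $n$-simplex preserving the orientation. Compositions of positive maps are positive, and so is the join of a positive map with the identity of a sphere. In charts, a positive map satisfies almost everywhere $\det Df>0$ and $|v|/L'\leq|Df\cdot v|\leq L'|v|$ for some constant $L'$. By \cite[Thm.2.16]{mv} these conditions characterize BLD maps among Lipschitz maps. Consequently, \emph{a positive map between closed Lipschitz manifolds is a BLD map}.

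\subsection{Preliminaries on topological manifolds}
We use the following results.

\smallskip
(A) \emph{Approximation} (\cite{s1}, \cite[\S4]{tv}). Let $f:V\to V'$ be a homeomorphism between Lipschitz manifolds without boundary of dimension $\neq4$, which is locally bi-Lipschitz near a closed set $K$. For each continuous $\varepsilon:V\to(0,\infty)$ there exists a locally bi-Lipschitz homeomorphism $V\to V'$ that is $\varepsilon$-close to $f$ and equals $f$ on $K$. The same holds in the quasiconformal category.

(B) \emph{Handles} (\cite{moi}, \cite[Essay III]{ks}, \cite[9.1]{fq}). Each compact topological manifold of dimension $\neq4$ has a handle decomposition.

(C) \emph{Transversality} (\cite{q}, \cite[9.5]{fq}). Let $S,G$ be locally flat submanifolds, closed as subsets, of a manifold $V$ without boundary. Let $\pi$ be the projection of a normal bundle of $G$. We say that $S$ is \emph{transverse} to $G$ if $S\cap G$ is a locally flat submanifold of $G$ and $S=\pi^{-1}(S\cap G)$ near $G$. If this holds outside a compact set, then it holds everywhere after moving $S$ by a compactly supported isotopy of $V$. There is no restriction on the dimensions.

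(D) \emph{PL structures} (\cite[Essay IV]{ks}, \cite[8.2, 10.2B]{fq}). Let $W$ be a manifold with a PL structure near a closed set $K\supset\partial W$. There is a class $\ks(W,K)\in H^4(W,K;\Z/2)$, compatible with shrinking $K$ and with multiplication by $S^1$. If $\dim W\geq5$ and the class vanishes, the PL structure near $K$ extends to $W$. For a compact connected $4$-manifold $C$ the invariant $\ks(C):=\ks(C,\partial C)\in\Z/2$ is additive under gluing along boundary components. The PL structure of a collar of $\partial C$ always extends to the complement of an interior point of $C$.

(E) \emph{A contractible manifold} \cite{f}. The Poincar\'e homology sphere $H$ bounds a compact contractible $4$-manifold $\Delta$ with $\ks(\Delta)=1$, whose double is $S^4$. In particular, $\Delta$ embeds in $\R^4$ with bicollared boundary.

\subsection{Removal of negative simplices}
Let $g$ be a non-degenerate simplicial map between oriented $n$-dimensional spaces. An $n$-simplex is \emph{negative} if $g$ reverses its orientation. When the target is a sphere, Alexander's construction removes such simplices.

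\begin{lem}\label{alex}
Let $P$ be a compact polyhedron of dimension $\leq n$ whose $n$-simplices are oriented and let $P_0\subset P$ be a subpolyhedron of dimension $<n$. Each non-degenerate PL map $P_0\to S^n$ extends to a non-degenerate positive PL map $P\to S^n$.
\end{lem}
\begin{proof}
As $S^n$ is $(n-1)$-connected, there exists a continuous extension $g$. By general position we may assume that $g$ is non-degenerate and simplicial. On each negative simplex $\sigma$ replace $g$ by a PL homeomorphism onto $S^n\setminus\Int g(\sigma)$ with the same boundary values.
\end{proof}

We also need targets in which the complement of a simplex is not a ball. We then cancel each negative simplex against an auxiliary sheet, in the spirit of Edmonds' work in dimension $3$ \cite{e}. The resulting handle is removed by an equivariant surgery of the kind introduced by Montesinos \cite{mo}.

\begin{lem}[Cancellation]\label{cancel}
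Let $N:=S^p\times B$, where $(p,B)$ is either $(4,S^1)$ or $(3,I\times S^1)$, and let $D\subset S^p$ be a $p$-simplex. Let $W$ be a compact connected oriented PL $5$-manifold and let $g:W\to N$ be a non-degenerate PL map such that:
\begin{itemize}
\item $g^{-1}(\partial N)\subset\partial W$ and $g$ is positive near $\partial W$.
\item $g^{-1}(D\times B)$ is a non-empty disjoint union of sets, called \emph{tubes}, each of which is mapped onto $D\times B$ by an orientation-preserving homeomorphism.
\end{itemize}
Then there exist a positive PL map $w:D\to S^p$, equal to the inclusion near $\partial D$, and a positive PL map $f:W\to N$ such that:
\begin{itemize}
\item[(i)] Near $\partial W$ the map $f$ equals the map $g_w$ obtained by replacing $g$ with $(w\times\id)\circ g$ on one of the tubes.
\item[(ii)] The $S^1$-components of $f$ and $g$ are homotopic relative to $\partial W$.
\end{itemize}
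\end{lem}
\begin{proof}
Make $g$ simplicial and let $\sigma_1,\dots,\sigma_r$ be the negative simplices. They lie in $\Int W$. Their images lie in $\Int N$ and do not meet $\Int D\times B$.

\step \emph{Auxiliary sheets.} Choose disjoint $(p-1)$-simplices $E_0,\dots,E_r$ in $\Int D$ and copies $S_0,\dots,S_r$ of $S^p$. Cut $D$ and $S_0$ along $E_0$ and reglue them crosswise. Do the same with $S_0$ and $S_i$ along $E_i$ for $1\leq i\leq r$. Each operation is a connected sum with a sphere, so the result is a PL ball. We identify it with $D$, keeping a neighborhood of $\partial D$ fixed, and let $w:D\to S^p$ be its natural projection.

Denote $\Pi:=\bigcup_jE_j\times B$. The complement of $g_w^{-1}(\Pi)$ in $W$ is the disjoint union of a copy $R$ of $W\setminus g^{-1}(\Pi)$ and copies $R_0,\dots,R_r$ of $N\setminus\Pi$. All these sets are connected. The sheets $R$ and $R_0$ meet with branching of order two over $\partial E_0\times B$, and so do $R_0$ and $R_i$ over $\partial E_i\times B$.

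\step \emph{Cancellation of the simplices.} For $1\leq i\leq r$ let $\sigma_i'$ be the copy of $g(\sigma_i)$ in $R_i$. Remove the interiors of $\sigma_i$ and $\sigma_i'$ and identify their boundaries by means of $g_w$. As $g_w$ has opposite signs on these two simplices, it induces a positive PL map $g':W'\to N$ on the resulting oriented polyhedron.

We claim: \emph{$W'$ is obtained from $W$ by surgery on $r$ disjoint $0$-spheres}. Take a slightly larger ball $\beta_i'\subset R_i$ around $\sigma_i'$ and a slightly smaller ball $\beta_i\subset\Int\sigma_i$. Identify the shell $\beta_i'\setminus\Int\sigma_i'$ with the shell $\sigma_i\setminus\Int\beta_i$, extending the identification of $\partial\sigma_i'$ with $\partial\sigma_i$. Then $W'$ is the manifold $W^\circ:=W\setminus\bigcup_i\Int(\beta_i\cup\beta_i')$ with each $\partial\beta_i$ glued to $\partial\beta_i'$, as claimed. In addition, $g'|_{W^\circ}$ is homotopic to $g_w|_{W^\circ}$ relative to $\partial W$. Indeed, they differ only on the shells $\sigma_i\setminus\Int\beta_i$, which both send into the ball $g_w(\beta_i')$.

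\step \emph{Symmetric circles.} For each $i$ choose a PL arc $c_i^+\subset\Int W'$ as follows. It starts at a branch point over $\partial E_0\times B$, runs in $R\cap W^\circ$ to $\partial\beta_i$, crosses this sphere once, and runs in $R_i\cap W^\circ$ to a branch point over $\partial E_i\times B$. It misses the other spheres $\partial\beta_j$. A positive simplicial map is a local homeomorphism outside the skeleton of codimension two. Hence, by general position we may assume that $g'$ is a local homeomorphism at the interior points of these arcs and embeds them with disjoint images. We also take the images normal to $\partial E_j\times B$ at their ends.

Let $c_i^-$ be the lift of $g'(c_i^+)$ to the closure of $R_0$. It has the same end points as $c_i^+$. The circles $c_i:=c_i^+\cup c_i^-$ are disjoint. Each $c_i$ meets $\partial\beta_i$ transversally in one point and misses $\partial\beta_j$ for $j\neq i$.

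\step \emph{Surgery on the circles.} A thin regular neighborhood $U_i$ of $g'(c_i)$ can be identified with $[-2,2]\times[-1,1]^4$ so that $g'(c_i)=[-1,1]\times\{0\}$ and the component $\widetilde U_i$ of $g'^{-1}(U_i)$ that contains $c_i$ is the double covering branched over $\{(\pm1,0)\}\times[-1,1]^3$. Let $\iota$ be the involution of $D^2\times D^4$ that is a reflection in each factor. Then $\widetilde U_i=\partial D^2\times D^4$, with core $c_i$, and $g'|_{\widetilde U_i}$ is the quotient map by $\iota$.

The quotient $(D^2\times\partial D^4)/\iota$ is also a PL ball. Indeed, it is the product of an interval with the mapping cylinder of the folding map $S^3\to D^3$, and this mapping cylinder is a $4$-ball. Its boundary is $\partial U_i$, so by coning it is PL homeomorphic to $U_i$ relative to the boundary. Thus, if we replace each $\widetilde U_i$ by $D^2\times\partial D^4$, we obtain a manifold $W''$ and a positive PL map $f:W''\to N$.

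The surgery on $c_i$ cancels the $i$th surgery on a $0$-sphere \cite[Ch.6]{rs}. Therefore $W''$ is PL homeomorphic to $W$ by a map that is the identity outside $r$ disjoint balls in $\Int W$, namely regular neighborhoods of the sets $\beta_i\cup c_i\cup\beta_i'$. This gives (i). Outside these balls $f$ is homotopic to $g_w$ relative to $\partial W$. As $S^1$ is aspherical and $g,g_w$ have the same $S^1$-component, (ii) follows.
\end{proof}

\section{Tilings of topological manifolds}\label{s3}

In this section we describe a closed manifold as a polyhedron with some joins of $4$-manifolds attached (Corollary \ref{join}). Our tilings are close to the cone complexes of McCrory \cite{mc}, but the tiles are topological manifolds. For a manifold $F$ we write $\mathring F:=F\setminus\partial F$.

\subsection{Tilings and refinements}

\begin{defn}
Let $W$ be a compact topological $m$-manifold. Let $\Tt$ be a finite family of compact connected manifolds contained in $W$, called \emph{tiles}, whose interiors $\mathring F$ partition $W$. Assume that $\partial W$ and the boundary of each tile are unions of tiles. If $U$ is a union of tiles and $G\subset U$ is a tile, let $L_U(G)$ be the order complex of the set of tiles $F$ with $G\subsetneq F\subset U$. We say that $\Tt$ is a \emph{tiling} if for each tile $G$ the complex $L_W(G)$ has dimension $m-\dim G-1$ and
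\begin{itemize}
\item it is a PL sphere if $G\not\subset\partial W$,
\item it is a PL ball with boundary $L_{\partial W}(G)$ if $G\subset\partial W$.
\end{itemize}
A tiling $\Tt'$ \emph{refines} $\Tt$ if each tile of $\Tt$ is tiled by the members of $\Tt'$ that it contains.
\end{defn}

If $G\subsetneq F$, then $L_{\partial F}(G)$ is the link in $L_W(G)$ of a maximal ascending chain that starts at $F$. Such a chain is an interior simplex, so $L_{\partial F}(G)$ is a PL sphere of dimension $\dim F-\dim G-2$, and $L_F(G)$ is the cone over it. Thus, a tiling induces tilings of each tile and of its boundary.

\begin{lem}\label{subst}
Let $\Tt$ be a tiling of $W$.
\begin{itemize}
\item[(i)] Let $\Tt'$ be a finite family of compact connected manifolds whose interiors partition $W$. If each tile of $\Tt$ is tiled by the members of $\Tt'$ that it contains, then $\Tt'$ is a tiling. In particular, refinement is transitive.
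\item[(ii)] If we refine the induced tiling of a tile $F$ and keep the tiles not contained in $F$, we obtain a refinement of $\Tt$.
\end{itemize}
\end{lem}
\begin{proof}
(i) Write $L'$ for the order complexes of $\Tt'$. Let $G'\in\Tt'$ and let $G\in\Tt$ be the tile whose interior contains that of $G'$. Then $L'_G(G')$ is a PL sphere. For each $F\in\Tt$ with $G\subsetneq F$, both $L'_F(G')$ and $L'_G(G')*L_F(G)$ are PL balls. Their boundaries are the unions of the corresponding complexes for the tiles $E\in\Tt$ with $G\subset E\subsetneq F$. Coning by induction on $\dim F$, we obtain a PL homeomorphism $L'_W(G')\cong L'_G(G')*L_W(G)$ that respects all these subcomplexes. The statement follows.

(ii) Let $E\not\subset F$ be a tile. By induction on $\dim E$ and (i), the new family tiles $\partial E$, so it tiles $E$. Now apply (i) to $W$.
\end{proof}

\subsection{Cutting a tiling along a hypersurface}
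Let $V$ be a closed tiled manifold. Fix an open collar $\partial F\times[0,\infty)\subset F$ in each tile. For each tile $G$ we define an open neighborhood $N_G$ of $\mathring G$ by induction on the dimension. We set $N_G\cap G:=\mathring G$,
$$
N_G\cap F:=(N_G\cap\partial F)\times[0,\infty)\quad\text{if $G\subsetneq F$},
$$
and $N_G\cap F:=\varnothing$ otherwise. The collar coordinates give a homeomorphism
\begin{equation}\label{tube}
N_G\cong\mathring G\times cL_V(G),\qquad\text{under which}\qquad N_G\cap F\cong\mathring G\times cL_F(G).
\end{equation}
As $cL_V(G)$ is a Euclidean space, the projection $\pi_G:N_G\to\mathring G$ is a normal bundle. It is computed by successive collar projections. Hence, if $E\subsetneq G$, the set $N_E\cap N_G$ is a union of fibers of $\pi_G$, and on it $\pi_E\circ\pi_G=\pi_E$.

\begin{lem}\label{cut}
Let $V=V_+\cup V_-$, where $V_\pm$ are compact submanifolds of codimension zero that meet along their common boundary $S$. After moving $V_\pm$ by an isotopy of $V$, the connected components of the sets $G\cap V_+$, $G\cap V_-$ and $G\cap S$, where $G$ runs over the tiles, form a refinement. It restricts to tilings of $V_+$, $V_-$ and $S$.
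\end{lem}
\begin{proof}
We make $S$ transverse to each $\mathring G$ by induction on $\dim G$. Assume that this is done for the tiles of smaller dimension. By \eqref{tube} and the equalities $\pi_E\circ\pi_G=\pi_E$, the hypersurface $S$ is transverse to $\mathring G$ near $\partial G$. Apply (C) in the complement of the union of the other tiles of dimension $\leq\dim G$. The isotopy has compact support there, so it preserves the transversality already achieved.

Now, if $G\subset F$, the sets $F\cap V_\pm$ and $F\cap S$ coincide near $\mathring G$ with $(\mathring G\cap V_\pm)\times cL_F(G)$ and $(\mathring G\cap S)\times cL_F(G)$. Thus, they are compact manifolds whose boundaries are unions of new tiles. Let $U\supset G$ be a union of old tiles and write $L'$ for the new order complexes.

If $G'$ is a component of $G\cap V_\pm$, then $L'_U(G')\cong L_U(G)$. If $G'$ is a component of $G\cap S$, then $L'_{U\cap S}(G')\cong L_U(G)$. In this case $L'_{U\cap V_\pm}(G')$ is the cylinder $L_U(G)\times I$ with one end coned off, the other end being $L'_{U\cap S}(G')$. Consequently, $L'_U(G')$ is the suspension of $L_U(G)$. All the conditions on order complexes follow.
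\end{proof}

\begin{prop}\label{balls}
Each tiling has a refinement in which all the tiles of dimension $\neq4$ are balls.
\end{prop}
\begin{proof}
We argue by induction on the dimension $m$ of the manifold. Assume first $m\neq4$. We claim: \emph{there exists a refinement whose $m$-dimensional tiles are balls}.

By (B) each $m$-dimensional tile $F$ has a handle decomposition. If it has more than one handle, write $F=F_+\cup F_-$, where $F_+$ is the last handle and $F_-$ is the union of the others. Put $A:=F_+\cap F_-$ and $V_\pm:=F_\pm\cap\partial F$, so $S:=V_+\cap V_-=\partial A$. Apply Lemma \ref{cut} to $\partial F$ and extend the isotopy to $F$. Add to the new tiles of $\partial F$ the connected components of $A$, $F_+$ and $F_-$.

Let us check that this is a tiling of $F$. For a component of $A$ the order complex consists of two points. For a tile of $\partial F$ not contained in $S$ it is the cone over its order complex in $\partial F$. For a tile contained in $S$, its order complexes in $V_+,V_-,A$ are three balls $B_+,B_-,B_0$ with the same boundary. Its order complex in $F$ is the union of the cones over $B_+\cup B_0$ and $B_-\cup B_0$, which is a ball with boundary $B_+\cup B_-$.

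By Lemma \ref{subst}(ii) we have a refinement in which $F$ is replaced by tiles with fewer handles and the other $m$-dimensional tiles are unchanged. The claim follows after finitely many steps.

Now let $m$ be arbitrary. If a tile of dimension $<m$ and $\neq4$ is not a ball, apply to it the induction hypothesis and Lemma \ref{subst}(ii). This lowers the number of such tiles and keeps those of dimension $m$, so the process ends.
\end{proof}

\subsection{Decomposition into joins}

\begin{cor}\label{join}
Let $M$ be a closed connected manifold of dimension $n\geq5$. There exist a finite simplicial complex $P$, a subcomplex $\Lambda$ of dimension $n-5$ and finitely many compact connected $4$-manifolds $C$ with triangulated boundary, each with a PL $(n-5)$-sphere $L_C\subset\Lambda$, such that:
\begin{itemize}
\item[(i)] The joins $\partial C*L_C$ are subcomplexes of $P$ that meet each other only in $\Lambda$, and $M$ is obtained from $P$ by attaching each $C*L_C$ along $\partial C*L_C$.
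\item[(ii)] $P\setminus\Lambda$ is a PL $n$-manifold with boundary $\bigcup_C(\partial C*L_C)\setminus\Lambda$.
\item[(iii)] For each non-empty simplex $\sigma$ of $\Lambda$, the space
$$
\Sigma_\sigma:=\lk_P(\sigma)\cup\bigcup_{L_C\supset\sigma}C*\lk_{L_C}(\sigma)
$$
is a topological sphere of dimension $n-1-\dim\sigma\geq4$.
\end{itemize}
In addition, $\Lambda$ may be replaced by any of its subdivisions.
\end{cor}
\begin{proof}
Apply Proposition \ref{balls} to the tiling $\{M\}$. Let $\Lambda$ be the order complex of the tiles of dimension $\geq5$. For a tile $G$ of dimension $\leq4$, let $\Lambda_G\subset\Lambda$ be spanned by those that contain $G$. As each tile of dimension $\geq5$ is the cone over its boundary, $M\cong\bigcup_{\dim G\leq4}G*\Lambda_G$.

The tiles of dimension $\leq3$ form a regular cell complex, which we identify with its order complex. Let $Q$ be the polyhedron obtained by adding to it a closed collar in each $4$-dimensional tile $G$. Let $C$ be the closure of the complement of that collar in $G$ and put $L_C:=\Lambda_G=L_M(G)$. Triangulate $Q$ compatibly with all the sets $Q\cap G$ and $\partial C$, and define $P:=\bigcup_G(Q\cap G)*\Lambda_G$. Then (i) holds.

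Near the points of $(G*\Lambda_G)\setminus\Lambda$ with $\dim G\leq3$, the polyhedron $P$ is PL homeomorphic to the order complex of the whole tiling. There these points lie in open stars of vertices $E$ with $\dim E\leq3$, whose links $\partial E*L_M(E)$ are PL spheres. Near the remaining points of $P\setminus\Lambda$, it is the product of a collar with $\R^{n-4}$. This proves (ii).

If $\sigma$ is the chain $F_0\subsetneq\dots\subsetneq F_j$, then
$$
\Sigma_\sigma=\partial F_0*L_{\partial F_1}(F_0)*\dots*L_{\partial F_j}(F_{j-1})*L_M(F_j)
$$
is a join of spheres, which proves (iii). Finally, a subdivision of $\Lambda$ extends to $P$ by joins. The space $\Sigma_{\sigma'}$ of a new simplex $\sigma'$ is an iterated suspension of $\Sigma_\sigma$, where $\sigma$ is the smallest old simplex that contains $\sigma'$.
\end{proof}

\section{Proof of Theorem \ref{circle}}\label{s4}

If $\ks(C)=0$, the map will be PL. Otherwise $C\times S^1$ has no PL structure of the required kind, and we concentrate the obstruction on a circle. Around this circle we repeat one PL map at all scales, as Heinonen and Rickman \cite{hr} do for the spaces of Semmes.

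\begin{proof}[Proof of Theorem \em\ref{circle}]
We distinguish three cases.

\step\label{zero} \emph{Assume $\ks(C)=0$.} Let $h$ be any positive PL map from a collar $U$ of $\partial C$ to $S^4$ that is not surjective. Such maps exist: use Lemma \ref{alex} to map $\partial C$ to $S^3$ and take the product with an interval. Choose a $4$-simplex $D^+\subset S^4\setminus h(U)$ and a smaller one $D\subset\Int D^+$. Embed a copy of $D^+$ linearly in a chart of $C\setminus U$, preserving the orientation. Define $g_0:C\to S^4$ to be $h$ on $U$ and the identity on $D^+$. Extend it continuously so that the rest of $C$ goes to the ball $S^4\setminus\Int D^+$.

Let $K$ be the union of $D$ and a smaller closed collar. As $C\setminus K$ is connected, the map $H^4(C,K;\Z/2)\to H^4(C,\partial C;\Z/2)$ is an isomorphism, so $\ks(C,K)=0$. By (D) the product PL structure near $K\times S^1$ extends to $W:=C\times S^1$. Approximate $g_0\times\id$ by a non-degenerate PL map $g$ that agrees with it near $K\times S^1$. If the approximation is close enough, $g$ is homotopic to $g_0\times\id$ relative to $\partial W$ and $g^{-1}(D\times S^1)$ is the single tube $D\times S^1$.

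Lemma \ref{cancel} provides a positive PL map $W\to S^4\times S^1$ that equals $h\times\id$ near $\partial W$. Its $S^1$-component is homotopic to the projection relative to $\partial W$, so it has a lift as in the statement.

\step\label{delta} \emph{Assume $C=\Delta$.} By (E) we may suppose that $0\in\Int\Delta\subset\R^4$, with the induced orientation, and that $H=\partial\Delta$ has a bicollar $H\times[-1,1]\subset\R^4\setminus\{0\}$. Choose an integer $m$ so large that $\frac1m(\Delta\cup(H\times[-1,1]))$ lies in $\Int\Delta$ and misses the bicollar. The \emph{shell} $A:=\Delta\setminus\Int(\frac1m\Delta)$ is connected and $\ks(A)=0$ by additivity. The bicollar gives PL collars of its two boundary components. If $\delta:\R^5\to\R^5$ denotes multiplication by $\frac1m$, we have
$$
(\Delta\setminus\{0\})\times\R=\bigcup_{j\geq0}\delta^j(A\times\R).
$$

We construct first the map on the shell. Let $h_0:H\to S^3$ be a positive PL map. Choose $3$-simplices $D\subset\Int D^+\subset S^3$ such that $h_0^{-1}(D^+)$ is a disjoint union of copies $D_1^+,\dots,D_d^+$ of $D^+$. By (D) the complement of a point in $A$ is a PL manifold. In it we join each $\frac1mD_i^+$ to $D_i^+$ by disjoint embedded copies of $D^+\times I$, which are products in the collars and are parametrized at both ends by the inverse of $h_0$. The orientations at the two ends agree, so this is possible.

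Define $g_0:A\to S^3\times I$ to be $h_0\times\id$ on small collars of both boundary components and the identity on each copy of $D^+\times I$. Extend it continuously so that the rest of $A$ goes to the contractible set $(S^3\setminus\Int D^+)\times(0,1)$. The complement in $A$ of the collars and of the copies of $D\times I$ is connected. As in \ref{zero}, we obtain a PL structure on $A\times S^1$, which is a product near the boundary, and an approximation of $g_0\times\id$ to which Lemma \ref{cancel} applies with $p=3$.

The resulting positive PL map has a lift $F:A\times\R\to S^3\times I\times\R$ that commutes with integer translations. Near both boundary components it equals $h_1\times\id$ \emph{for the same map} $h_1:H\to S^3$, because the modification by $w$ takes place along a whole tube.

Identify $S^3\times I$ radially with the region between $\frac1mS^3$ and $S^3$ in $\R^4$. Define $\Phi:\Delta\times\R\to\R^5$ to be $\delta^jF\delta^{-j}$ on $\delta^j(A\times\R)$ and the identity on the axis $\{0\}\times\R$. These definitions agree on the common boundaries. The map $\Phi$ commutes with integer translations, because $\delta^jF\delta^{-j}$ commutes with the translation by $m^{-j}$. It is continuous, because it moves the points of $\delta^j(A\times\R)$ by $O(m^{-j})$. The PL structures of the sets $\delta^j(A\times\R)$ fit together into a PL structure of $(\Delta\setminus\{0\})\times\R$.

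We claim: \emph{there exists a homeomorphism $\Psi$ of $\Delta\times\R$ onto a closed domain $\Omega\subset\R^5$ that commutes with $\delta$ and with integer translations, is the identity on the axis, and outside the axis is locally bi-Lipschitz from this PL structure to the Euclidean metric.}

Apply (A) to the identity of $H\times(-1,1)\times S^1$, from the product PL structure to the structure induced by $\R^4\times S^1$. With a suitable $\varepsilon$ we obtain a homeomorphism that extends by the identity to $\R^4\times S^1$ and lifts to a periodic homeomorphism $\theta$ of $\R^5$ close to the identity. The homeomorphisms $\delta^j\theta\delta^{-j}$, where $j\geq0$, have disjoint supports. Their product $\Theta$ is a periodic homeomorphism of $\R^5$.

The embedding $A\times S^1\to\R^4\times S^1$ induced by $\Theta$ is locally bi-Lipschitz near the boundary. By (A), applied to the interior, there exists a close bi-Lipschitz embedding with the same image that agrees with it near the boundary. Let $\psi$ be its lift close to $\Theta$. Then the map $\Psi$ equal to $\delta^j\psi\delta^{-j}$ on $\delta^j(A\times\R)$ and to the identity on the axis satisfies the claim, with $\Omega=\Theta(\Delta\times\R)$.

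Endow $\Delta\times S^1$ with the Lipschitz structure of $\Omega/\Z$. The map $\Phi\circ\Psi^{-1}$ is locally Lipschitz outside the axis, and it is an orientation-preserving bi-Lipschitz embedding near almost every point. The constants are uniform, because $A\times S^1$ is compact and the map commutes with $\delta$. Being continuous, it is also locally Lipschitz along the axis. Thus, $\Phi$ induces a positive map $\Delta\times S^1\to B^4\times S^1\subset S^4\times S^1$, where $B^4$ is the ball bounded by $S^3$, and (i)--(iii) hold.

\step \emph{Assume $\ks(C)=1$.} Embed $\Delta$ in a chart of $\mathring C$. The manifold $C':=C\setminus\Int\Delta$ is connected and $\ks(C')=0$. Apply \ref{delta} to $\Delta$. Then apply \ref{zero} to $C'$, choosing $h$ on the collar of $H$ to be $h_1\times\id$, with values in an exterior collar of $B^4\subset S^4$. The two Lipschitz structures and the two maps match along $H\times S^1$, as required.
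\end{proof}

\section{Proof of Theorem \ref{main}}\label{s5}

We begin with the metric spaces associated to a $4$-manifold $C$ as in Theorem \ref{circle}. Let $t:C\times\R\to\R$ be the last component of $\Phi$. Lift a length metric of $C\times S^1$ to $C\times\R$ and denote its length element by $d\ell$. Let $Y$, $Z_+$ and $Z_-$ be the completions of $C\times\R$ with respect to
$$
2^{-|t|}\,d\ell,\qquad 2^{-t}\,d\ell\qquad\text{and}\qquad 2^{t}\,d\ell.
$$
The function $t$ differs from the projection onto $\R$ by a bounded amount and equals it on $U\times\R$. Therefore $Y$ is homeomorphic to $C*S^0$ and $Z_\pm$ are homeomorphic to $cC$. A generator of the translations acts on $Z_\pm$ as a dilation, and it corresponds to multiplication by $2$ in $cC$. Near its two tips $Y$ is isometric to neighborhoods of the vertices of $Z_+$ and $Z_-$.

For a compact polyhedron $K$ the same constructions on $K\times\R$ give the usual metrics of $K*S^0$ and $cK$, with radial coordinates $2^{-|t|}$ and $2^{\mp t}$. In particular, $Y$ and $Z_\pm$ contain bi-Lipschitz copies of $U*S^0$ and $cU$ (use Remark \ref{dil} at the tips). As $\Phi$ preserves the weight $2^{-|t|}$, it extends to a positive map
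$$
\phi:Y\to S^4*S^0,\qquad\text{with}\qquad\phi=h*\id\ \text{ on }\ \partial C*S^0.
$$
Let $b:cY\to cS^4\times\R\to\R$ be the last component of the cone of $\phi$. It is Lipschitz. The cone over the two tips is a line in $cY$, parametrized by $b$, which we call the \emph{axis}.

\begin{lem}\label{prod}
Near each point of the axis with $\pm b>0$ there exists a map $\zeta$ with values in $Z_\pm$ such that $(\zeta,b)$ is a bi-Lipschitz homeomorphism onto an open subset of $Z_\pm\times\R$ and is the identity on $c(\partial C)\times\R$.
\end{lem}
\begin{proof}
Assume $b>0$. Write nearby points as $s\cdot z$, where $z\in Y$ is regarded as a point of $Z_+$ close to the vertex, and put $|z|:=2^{-t(z)}$. Then $b=s(1-|z|)$, so $(z,b)$ are bi-Lipschitz coordinates. On $c(\partial C)\times\R$ the point $s\cdot z$ is $(sz,b)$. Let $\lambda\in[0,1]$ be the coordinate of the collar $U$, which vanishes on $\partial C$. Define $\zeta:=s^{1-\lambda}z$ if $z\in cU$ and $\zeta:=z$ otherwise.

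The change from $(z,b)$ to $(\zeta,b)$ preserves $b$ and each ray of $cU$, and it adds $(1-\lambda)\log\frac{b}{1-|z|}$ to $\log|z|$. This is a bounded Lipschitz function of $(\lambda,b,\log|z|)$ and it is non-decreasing in $\log|z|$. Hence the change is bi-Lipschitz.
\end{proof}

\begin{proof}[Proof of Theorem \em\ref{main}]
By (A) it is enough to construct one Lipschitz manifold $X$ homeomorphic to $M$ and a positive map $X\to S^n$. If $n\leq3$, take a triangulation of $M$ and use Lemma \ref{alex}. Assume $n\geq5$.

\step \emph{The space $X$.} Apply Corollary \ref{join}. Each manifold $C$ is orientable, because $\mathring C\times\R^{n-4}$ is open in $M$. Orient it and apply Theorem \ref{circle}. We omit the index $C$ from the objects $Y,Z_\pm,\phi,b,\zeta$ associated to it. Choose a PL homeomorphism $L_C\cong S^0*S^{n-6}$ and define the \emph{block} $B_C:=Y*S^{n-6}$, which is homeomorphic to $C*L_C$. Let $X$ be the metric space obtained by attaching the blocks to $P$ along $\partial C*L_C$. It is homeomorphic to $M$.

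Subdivide $\Lambda$ so that the chosen homeomorphisms send each simplex linearly into a simplex. Let $b_C:cL_C=\R\times\R^{n-5}\to\R$ be the first coordinate. It is linear, and does not change sign, on the cone over each simplex of $L_C$.

\step\label{trans} \emph{Transversal spaces.} Let $\sigma$ be a simplex of $\Lambda$, possibly empty. For each $C$ with $\sigma\subset L_C$ put $K_{C,\sigma}:=c(\lk_{L_C}(\sigma))$ and
$$
B_{C,\sigma}:=\begin{cases}
Z_\pm\times K_{C,\sigma}&\text{if $\pm b_C>0$ at a vertex of $\sigma$},\\
\{(y,u)\in cY\times K_{C,\sigma}:\ b(y)=b_C(u)\}&\text{if $b_C=0$ on $\sigma$}.
\end{cases}
$$
Let $T_\sigma$ be obtained by attaching these spaces to $c(\lk_P(\sigma))$ along $c(\partial C)\times K_{C,\sigma}$. In the second case the projection $K_{C,\sigma}\to\R^{n-4}/\operatorname{span}(\sigma)$ is a homogeneous PL homeomorphism that turns $b_C$ into a coordinate. Thus, $B_{C,\sigma}\cong cY\times\R^{n-6-\dim\sigma}$. We deduce:
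\begin{itemize}
\item $T_\varnothing=cX$.
\item $T_\sigma$ has a dilation, and there is a homeomorphism $T_\sigma\cong c\Sigma_\sigma$ that turns it into multiplication by $2$.
\item $T_\sigma\setminus c(\lk_\Lambda(\sigma))$ is a Lipschitz manifold. Indeed, by Corollary \ref{join}(ii) it is obtained by gluing Lipschitz manifolds along their boundaries. For the same reason $X\setminus\Lambda$ is a Lipschitz manifold.
\end{itemize}

\step\label{local} Let $x\neq0$ be a point of $c(\lk_\Lambda(\sigma))$. Let $v$ be a vertex of $\lk_\Lambda(\sigma)$ whose coordinate at $x$ is positive and put $\tau:=\sigma*v$. We claim: \emph{a neighborhood of $x$ in $T_\sigma$ is bi-Lipschitz homeomorphic to an open subset of $\R\times T_\tau$}.

Near $x$ the points of $c(\lk_P(\sigma))$ are written uniquely as $av+u$, where $a>0$ and $u\in c(\lk_P(\tau))$. Send such a point to $(a,u)$. Next, let $B_{C,\sigma}$ contain $x$. If $\sigma$ and $\tau$ fall under the same case of the definition in \ref{trans}, send $(y,av+u)$ to $(a,(y,u))$. Otherwise $b_C$ vanishes on $\sigma$ and $\pm b_C(v)>0$, so $\pm b_C(x)>0$. In this case we send
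\begin{equation}\label{mixed}
(y,av+u)\mapsto(a,(\zeta(y),u))\in\R\times Z_\pm\times K_{C,\tau}.
\end{equation}
This is bi-Lipschitz near $x$ by Lemma \ref{prod}, because $b(y)=b_C(av+u)$. All these maps agree on the attaching sets, and the claim follows.

\step\label{eucl} We prove next: \emph{if $\sigma\neq\varnothing$, then $T_\sigma$ is bi-Lipschitz homeomorphic to $\R^q$, where $q:=n-\dim\sigma$}. The passage to the quotient by a dilation is taken from Siebenmann--Sullivan \cite{ss}.

We argue by descending induction on $\dim\sigma$. By \ref{trans}, \ref{local} and the induction hypothesis, $T_\sigma\setminus\{0\}$ is a Lipschitz manifold. By Corollary \ref{join}(iii) its quotient by the dilation is homeomorphic to $S^{q-1}\times S^1$. As $q\geq5$, by (A) this homeomorphism is homotopic to a bi-Lipschitz one. The latter lifts to a locally bi-Lipschitz homeomorphism $T_\sigma\setminus\{0\}\to\R^q\setminus\{0\}$ that commutes with the dilations. By Remark \ref{dil} it extends to a bi-Lipschitz homeomorphism $T_\sigma\to\R^q$.

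\step We check now: \emph{$X$ is a Lipschitz manifold}.

It only remains to consider a point $x\in\Lambda$. The space $X$ is the level set $\{\rho=1\}$ of the radial coordinate $\rho$ of $T_\varnothing=cX$. By \ref{local} and \ref{eucl} a neighborhood of $x$ in $cX$ is bi-Lipschitz homeomorphic to an open subset of $\R\times T_v\cong\R\times\R^n$, with first coordinate $a$.

The difference $\rho-a$ does not depend on $a$, except on the blocks where \eqref{mixed} is used. On these, with the notation of the proof of Lemma \ref{prod}, we have $\rho=a+|u|+s|z|$. For fixed $\zeta$ and $u$ the derivative of $s|z|$ with respect to $a$ is $O(|z|)$, which is small near $x$. Thus, near $x$ the Lipschitz function $\rho$ satisfies $\frac12\leq\partial\rho/\partial a\leq2$. Consequently, $X$ is near $x$ the graph of a Lipschitz function on an open subset of $\R^n$.

\step \emph{The map.} Give $X$ the orientation of $M$. For each $C$ orient the PL $n$-sphere $S^4*L_C=S^4*S^0*S^{n-6}$ so that $\phi*\id:B_C\to S^4*L_C$ is positive. Choose a non-degenerate PL map $\chi:\Lambda\to S^n$. By Lemma \ref{alex} each restriction $\chi|_{L_C}$ extends to a positive PL map $\chi_C:S^4*L_C\to S^n$. Define $f:=\chi$ on $\Lambda$ and
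$$
f:=\chi_C\circ(\phi*\id)\quad\text{on $B_C$}.
$$
These definitions agree on the overlaps, which lie in $\Lambda$. On $\partial C*L_C$ the map $f$ equals $\chi_C\circ(h*\id)$, so it is PL and non-degenerate. By Lemma \ref{alex} its restriction to $\Lambda\cup\bigcup_C\partial C*L_C$ extends to a positive PL map on $P$. The resulting map $f:X\to S^n$ is positive on $P$ and on each of the finitely many blocks. Hence it is positive, as required.
\end{proof}

\appendix
\section{Rings of Lipschitz functions}\label{app}

Let $M$ be a closed connected oriented Lipschitz manifold and let $f:M\to S^n$ be a BLD map of degree $d$. Composition with $f$ makes the ring $\Lip(S^n)$ of real Lipschitz functions a subring of $\Lip(M)$. We study this extension by taking symmetric functions along the fibers. The method is classical for analytic coverings \cite[Ch.III]{gr}, and Baro--Fernando--Gamboa \cite{bfg} applied it to semialgebraic branched coverings.

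For $y\in S^n$ let $x_1(y),\dots,x_d(y)$ be the points of $f^{-1}(y)$, each repeated according to its local index. If $u\in\Lip(M)$ and $e_k$ is the $k$th elementary symmetric polynomial, put
$$
e_k(u)(y):=e_k\big(u(x_1(y)),\dots,u(x_d(y))\big).
$$
We claim: \emph{$e_k(u)\in\Lip(S^n)$}.

Fix $y\in S^n$ and a small ball $V$ centered at $y$. Then $f^{-1}(V)$ is a disjoint union of neighborhoods $V_x$ of the points $x\in f^{-1}(y)$. For each $y'\in V$ the local indices of the points of $f^{-1}(y')\cap V_x$ add up to that of $x$ \cite[I.4]{r}. If $x'$ is one of these points, the geodesic from $y'$ to $y$ has a lift that starts at $x'$ \cite[II.3]{r}. This lift ends at $x$, so $\operatorname{dist}(x,x')\leq L\operatorname{dist}(y,y')$. Therefore
$$
|e_k(u)(y)-e_k(u)(y')|\leq K\operatorname{dist}(y,y')\quad\text{for each $y'\in V$},
$$
where $K$ does not depend on $y$. As $S^n$ is a geodesic space, the claim follows.

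The function $u$ is a root of the monic polynomial ${\tt t}^d+\sum_{k=1}^d(-1)^k(e_k(u)\circ f)\,{\tt t}^{d-k}$. In addition, $u\mapsto\frac1de_1(u)$ is a $\Lip(S^n)$-linear retraction onto $\Lip(S^n)$. Together with Theorem \ref{main} this gives the following.

\begin{cor}
Let $M$ be a closed connected oriented Lipschitz manifold of dimension $n\geq2$, $n\neq4$. Then $\Lip(M)$ is an integral extension of $\Lip(S^n)$ and contains it as a direct summand.
\end{cor}

\end{document}
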